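\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\E{\mathbb E}
\def\R{\mathbf R}
\def\P{\mathcal P}
\def\ep{\varepsilon}
\newcommand{\nt}[1]{\|#1\|_{\mathbb T}}

\begin{document}

\title[The polynomial Rado theorem]{A triple exponential bound for the polynomial Rado theorem and dynamical consequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\P$ be a finite family of rational polynomials of the form $x_j+f(x_1,\dots,x_{j-1})$ with $f(0)=0$. It is shown that every $r$-colouring of $\{1,\dots,N\}$ contains a monochromatic set $\{p(\mathbf u):p\in\P\}$ as soon as $N\ge\exp\exp\exp(r^C)$, where $C$ depends only on $\P$. This covers the polynomial forms of the theorems of Brauer, Folkman, Rado and Deuber. Two exponentials are necessary in general. The proof is a density increment argument on boxes in the ring $\Z[t]$.

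As a consequence, we bound the first polynomial multiple return of every point of a topological dynamical system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $\N=\{1,2,\dots\}$, $[N]=\{1,\dots,N\}$ and $\exp_3(x)=\exp\exp\exp x$. An \emph{$r$-colouring} of a set is a partition into $r$ classes, some of which may be empty. We always take $r\ge2$.

\subsection{Combinatorial motivation}
Let $p_1,\dots,p_k$ be integer polynomials vanishing at $0$. Bergelson and Leibman \cite{BL} proved that every finite colouring of $\N$ contains a monochromatic configuration $m+p_1(n),\dots,m+p_k(n)$ with $n\neq0$. Huang, Shao and Ye \cite{HSY} showed that such configurations are abundant: if $S\subseteq\Z$ is piecewise syndetic, then the pairs $(m,n)$ that place the configuration in $S$ form a piecewise syndetic subset of $\Z^2$. This extended a theorem of Furstenberg and Glasner \cite{FG} and answered a question of Bergelson and Hindman \cite{BH}.

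These proofs rest on compactness, and they do not tell us how far we must look to find a configuration. We study that problem for the following larger class, in which the parameters have to be of the right colour too.

\begin{de}
A \emph{triangular system} in $m$ variables is a finite set $\P\subseteq\Q[x_1,\dots,x_m]$ that contains $x_1,\dots,x_m$ and whose members all have the form
\[x_j+f(x_1,\dots,x_{j-1}),\qquad f(0,\dots,0)=0 .\]
\end{de}

Linear triangular systems give Deuber's $(m,p,c)$-sets \cite{De}. They account for the theorems of Schur, Brauer and Folkman, and for Rado's theorem \cite{Ra}. The system $\{x_1,x_2,x_2+p_1(x_1),\dots,x_2+p_k(x_1)\}$ gives the polynomial van der Waerden theorem with a difference of the same colour, which follows from \cite{BM}. Bergelson, Johnson and Moreira \cite{BJM} proved, in different notation, that every triangular system is partition regular.

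For linear systems there are good bounds. Building on the work of Gowers \cite{G01}, Chapman and Prendiville \cite{CP} proved a bound doubly exponential in $r$ for Brauer's theorem, and Sanders \cite{Sa} did so for Rado's theorem.

For nonlinear systems much less is known. Gowers \cite{G00} drew attention to the problem of finding reasonable bounds in the theorems of Bergelson and Leibman. Such bounds have been obtained in the translation-invariant case for special families: homogeneous ones \cite{Pr}, those of distinct degrees \cite{PP,Pe,SW}, and multiples of one polynomial \cite{AS}; see also \cite{BGS}. For arbitrary families, the best bounds we know of in the literature are the primitive recursive ones of Shelah \cite{Sh}, which improved on Walters \cite{Wa}; see the account in \cite{KGRW}. A density theorem for a translation-invariant pattern does not control the colour of the difference, so even the special families leave the following question open.

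\begin{ques}\label{q1}
Let $\P$ be a triangular system. Does every $r$-colouring of $[N]$ contain a monochromatic copy of $\P$ once $N$ exceeds a tower in $r$ of fixed height?
\end{ques}

\subsection{Dynamical motivation}
Let $T$ be a homeomorphism of a compact metric space $X$. Suppose that $(X,T)$ is minimal, and let $U$ be a neighbourhood of $x\in X$. The theorem of \cite{HSY} comes from the fact that
\begin{equation}\label{returns}
\{(m,n)\in\Z^2:\ T^{m+p_1(n)}x\in U,\ \dots,\ T^{m+p_k(n)}x\in U\}
\end{equation}
is piecewise syndetic. The proof passes through pro-nilfactors and the universal minimal system, and gives no estimate. The natural measure of the size of $U$ is the least $r$ with $X=\bigcup_{i=1}^rT^{-i}U$.

\begin{ques}\label{q2}
Does the set \eqref{returns} contain a point of $\N^2$ whose coordinates are bounded by a tower in $r$ of fixed height?
\end{ques}

\subsection{Main results of the paper}
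Both questions have a positive answer, and height three suffices for every system.

\medskip
\noindent\textbf{Theorem A:} \emph{Let $\P$ be a triangular system in $m$ variables and let $q\in\N$. There is $C=C(\P,q)$ with the following property. If $N\ge\exp_3(r^C)$, then for every $r$-colouring of $[N]$ there is $\mathbf u\in(q\N)^m$ such that the numbers $p(\mathbf u)$, $p\in\P$, are distinct elements of $[N]$ of one colour.}
\medskip

At most one exponential can be removed. Indeed, the well-known colouring with classes $\{1\}$ and $[2^{2^i},2^{2^{i+1}})$, $0\le i\le r-2$, has no monochromatic set $\{u_1,u_2,u_2+u_1^2\}$. We do not decide whether the true height is two or three.

Theorem A applies to polynomial perturbations of every system that Rado's theorem covers.

\medskip
\noindent\textbf{Theorem B:} \emph{Let $\mathsf A$ be a rational $l\times k$ matrix of rank $l$ that satisfies Rado's columns condition, and let $P_1,\dots,P_l\in\Q[y_1,\dots,y_n]$ vanish at the origin. There is $C$ such that, for $N\ge\exp_3(r^C)$, every $r$-colouring of $[N]$ contains a monochromatic solution $x_1,\dots,x_k,y_1,\dots,y_n$ of}
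\[\mathsf A\mathbf x=(P_1(\mathbf y),\dots,P_l(\mathbf y))^{\mathsf T}.\]

The next theorem answers Question \ref{q2}.

\medskip
\noindent\textbf{Theorem C:} \emph{Let $\P$ be a triangular system in $m$ variables. There is $C$ such that the following hold for $N\ge\exp_3(r^C)$.}
\begin{enumerate}
\item \emph{If $S\subseteq\Z$ and $b+[N]\subseteq\bigcup_{i=1}^r(S-i)$, then there are $i\in[r]$ and $\mathbf u\in[N]^m$ with $b+i+p(\mathbf u)\in S$ for all $p\in\P$.}
\item \emph{If $T:X\to X$ is a homeomorphism and $X=\bigcup_{i=1}^rT^{-i}U$, then for every $x\in X$ there are $i\in[r]$ and $\mathbf u\in[N]^m$ with $T^{i+p(\mathbf u)}x\in U$ for all $p\in\P$.}
\end{enumerate}
\medskip

All three theorems come from an abundance statement in the ring $\R=t\Z[t]$. A \emph{monomial} is an element $w=\rho t^b$ with $\rho,b\in\N$. We put
\[B_w(d,L)=\Big\{\sum_{j=1}^dc_jw^j:\ c_j\in\{0,1,\dots,L-1\}\Big\},\qquad B(d,L)=B_t(d,L).\]
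Call $\mathbf a\in\N^m$ \emph{admissible} for $\P$ if two conditions hold. First, its entries are multiples of a common denominator of the coefficients of $\P$. Second, for all distinct $p,p'\in\P\cup\{0\}$, the homogeneous part of $p-p'$ of top degree does not vanish at $\mathbf a$. Admissible vectors clearly exist.

\medskip
\noindent\textbf{Theorem D:} \emph{Let $\mathbf a$ be admissible for a triangular system $\P$ in $m$ variables. There is $C=C(\P,\mathbf a)$ with the following property. Given $r\ge2$, $d\ge1$ and $M\ge2$, put $\Lambda=d\exp(r^C)$. Then there are}
\[d^*\le\Lambda,\qquad L^*\le M^{\exp(\Lambda^C)}\]
\emph{such that every $r$-colouring of $B(d^*,L^*)$ admits a colour class $A$, a point $\mathbf u\in\R^m$ and a monomial $w$ with $B_w(d,M)\subseteq B(d^*,L^*)$ and}
\[\#\{y\in B_w(d,M):\ p(\mathbf u+y\mathbf a)\in A\text{ for all }p\in\P\}\ge r^{-C}M^d.\]

\subsection{The main ideas of the proofs}
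A density increment in $\Z$ passes to a progression of some large difference $\rho$. This replaces $p(y)$ by $p(\rho y)/\rho$, and so destroys a general polynomial pattern. We work in $\R$ instead. The substitution $t\mapsto\rho t$ is a ring homomorphism, so the boxes $B_w(d,L)$ are a family of sets on which the pattern never changes. As with the induced systems of \cite{HSY}, nonlinearity is paid for with dimension. This choice of ambient sets is the main new point.

The dimension $d$ drops by a factor at each increment, so it has to be large at the start, and the inverse theorem for the Gowers norms loses a factor $\exp(d^{O(1)})$ on a $d$-dimensional box. Increments that small would be useless. We avoid them by building a dense model. It yields an increment by a fixed factor, and the loss is charged to the side length only.

To control the colour of the parameters, we follow all colours at once and record the largest density of each on translates of the current box. This device is due to Chapman and Prendiville \cite{CP} and Sanders \cite{Sa} in the linear case.

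We then argue by induction on the number of variables. The induction hypothesis gives many monochromatic solutions on a line $\mathbf u+y\mathbf a$. The base point $\mathbf u$ is much larger than $y$ and is out of our control, so we need a uniformity estimate that does not depend on the lower-order coefficients of the polynomials. This is Proposition \ref{control}.

Several tools are adapted from earlier work.
\begin{itemize}
\item Proposition \ref{control} combines Bergelson's PET induction \cite{Be} with concatenation, which was introduced by Tao and Ziegler \cite{TZ} and made quantitative in \cite{PP,Pe,KKL}. That only leading coefficients matter was seen in other settings in \cite{DFKS,KKL}.
\item Section \ref{sec-tile} follows Schmidt \cite{Sc}, Green and Tao \cite{GT09}, and Leng, Sah and Sawhney \cite{LSS2}. We give proofs because we need many variables and explicit dependence on the degree.
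\item The minimax argument in Section \ref{sec-model} is that of the dense model theorem \cite{G10,RTTV}.
\end{itemize}
The only deep result that we use without proof is the inverse theorem of Leng, Sah and Sawhney \cite{LSS1}.

\subsection{Organization of the paper}
Section \ref{sec-pre} contains the preliminaries. In Section \ref{sec-tile} we tile a box by smaller boxes on which given nilsequences are nearly constant, and in Section \ref{sec-model} we deduce the dense model. Section \ref{sec-control} proves the uniformity estimate. Theorem D is proved in Section \ref{sec-D}, and Theorems A, B and C in Section \ref{sec-cons}. Section \ref{sec-open} lists some questions.

\section{Preliminaries}\label{sec-pre}

We write $e(\theta)=\exp(2\pi i\theta)$, and $\nt\theta$ for the distance from $\theta$ to $\Z$. Averages over finite sets are uniform.

\subsection{Boxes}
For $v\in\Z[t]$, let $\|v\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. For a monomial $w$, the substitution $v\mapsto v(w)$ is an injective ring endomorphism of $\Q[t]$. It maps $\R$ into $\R$ and $B(d,L)$ onto $B_w(d,L)$, and it commutes with the evaluation of rational polynomials. When convenient we identify $\{v\in\R:\deg v\le d\}$ with $\Z^d$.

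We say that a translation \emph{moves a distribution by $\ep$} if it changes the distribution by at most $\ep$ in total variation. A finite set stands for its uniform distribution. Two facts will be used often.
\begin{enumerate}
\item[(B1)] If $v\in\R$ and $\deg v\le d$, then translation by $v(w)$ moves $B_w(d,L)$ by $\|v\|/L$.
\item[(B2)] Let $S,B\subseteq\R$ be finite, and suppose that translation by each element of $B$ moves $S$ by $\ep$. If $A$ has density $\alpha$ on $S$, then $A$ has density at least $\alpha-\ep$ on some translate of $B$.
\end{enumerate}
The second follows by averaging over the translates $x+B$ with $x\in S$.

\subsection{Box norms}
Let $v_1,\dots,v_n$ be independent random variables, and let $b_i$ be a $1$-bounded function of them that does not depend on $v_i$. Applying the Cauchy--Schwarz inequality $n$ times gives
\begin{equation}\label{GCS}
\Big|\E\,F(v_1,\dots,v_n)\prod_{i=1}^nb_i\Big|^{2^n}\le\E\prod_{\omega\in\{0,1\}^n}\mathcal C^{|\omega|}F(v_1^{\omega_1},\dots,v_n^{\omega_n}).
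\end{equation}
Here $\mathcal C$ is complex conjugation, and $v_i^0,v_i^1$ are independent copies of $v_i$.

Let $G$ be a finite abelian group with a homomorphism $\R\to G$. We write $x+v$ for the resulting translation of $x\in G$ by $v\in\R$. Given finitely supported distributions $S_1,\dots,S_n$ on $\R$ and $f:G\to\mathbb R$, define
\[\|f\|_{S_1,\dots,S_n}^{2^n}=\E_{x\in G}\,\E_{v_i^0,v_i^1\sim S_i}\prod_{\omega\in\{0,1\}^n}f(x+v_1^{\omega_1}+\dots+v_n^{\omega_n}).\]
If all $n$ distributions equal $K$, we write $\|f\|_{U^n(K)}$. By Cauchy--Schwarz,
\[|\E f|\le\|f\|_{U^n(K)}\le\|f\|_{U^{n+1}(K)}.\]

\begin{lem}\label{CS}
Let $\xi,\zeta_1,\dots,\zeta_n$ be independent, finitely supported random elements of an abelian group. Let $\ell$ be a homomorphism from this group to $G$ such that $\ell(\xi)$ is uniform. Let $f$ and $b_1,\dots,b_n$ be real and $1$-bounded. Suppose that, for each $i$:
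\begin{itemize}
\item translation by any value of $\zeta_i$ fixes $b_i$ and moves the law of $\xi$ by $\ep$;
\item $\ell(\zeta_i)$ is distributed as the image of $S_i$ in $G$.
\end{itemize}
Then
\[\Big|\E\,f(\ell(\xi))\prod_{i=1}^nb_i(\xi)\Big|\le\|f\|_{S_1,\dots,S_n}+2n\ep.\]
\end{lem}

\begin{proof}
Replace $\xi$ by $\xi+\zeta_1+\dots+\zeta_n$, at a cost of at most $2n\ep$. For fixed $\xi$, the factor $b_i$ does not depend on $\zeta_i$. Apply \eqref{GCS} in the variables $\zeta_i$, and then H\"older's inequality in $\xi$.
\end{proof}

\subsection{Nilmanifolds and nilsequences}
We follow the conventions of \cite{GT12,LSS1}. A filtered nilmanifold $\mathsf G/\Gamma$ of degree at most $s$ has a filtration $\mathsf G=\mathsf G_0=\mathsf G_1\supseteq\dots\supseteq\mathsf G_{s+1}=\{1\}$ and an adapted Mal'cev basis $X_1,\dots,X_n$. Every element is uniquely a product $\exp(t_1X_1)\cdots\exp(t_nX_n)$, and the $t_l$ are its \emph{coordinates}. The lattice $\Gamma$ consists of the elements with integer coordinates.

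The indices $l$ with $X_l\in\log\mathsf G_j\setminus\log\mathsf G_{j+1}$ form the $j$th \emph{layer}. The layers are consecutive blocks, and the coordinates in the $j$th layer define a homomorphism on $\mathsf G_j$ with kernel $\mathsf G_{j+1}$.

If the nilmanifold has complexity at most $Z$, then the structure constants of the basis are at most $Z$ in absolute value. The metric on $\mathsf G$ is the largest right-invariant metric for which the distance from $g$ to $1$ is at most the supremum norm of the coordinates of $g$. The space $\mathsf G/\Gamma$ carries the quotient metric.

\begin{lem}\label{Lip}
The map from coordinates in $[-2,2]^n$, with the supremum norm, to $\mathsf G/\Gamma$ has Lipschitz constant at most $n(1+2nZ)^{sn}$.
\end{lem}

\begin{proof}
Writing $\exp Y=\exp(Y/N)^N$ and letting $N\to\infty$, we see that $\exp Y$ lies within distance $|Y|_\infty$ of $1$. If $g$ and $g'$ differ only in the $l$th coordinate, by $\tau$, then $g{g'}^{-1}=\exp(\tau\,\mathrm{Ad}_aX_l)$. Here $a$ is a product of at most $n$ elements $\exp(t_iX_i)$ with $|t_i|\le2$. Since $\mathrm{ad}\,X_i$ has norm at most $nZ$ and its $s$th power vanishes, $\|\mathrm{Ad}_a\|\le(1+2nZ)^{sn}$. Now change the coordinates one at a time.
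\end{proof}

A map $g:\Z^d\to\mathsf G$ is \emph{polynomial} if, for every $j$, its $j$-fold discrete derivatives take values in $\mathsf G_j$. Polynomial maps form a group under pointwise multiplication \cite[Proposition 6.2]{GT12}, and they remain polynomial after an affine change of variable. The definition also gives the following two facts.
\begin{itemize}
\item If $g$ is polynomial with values in $\mathsf G_j$, then its coordinates in the $j$th layer are real polynomials of degree at most $j$.
\item If $l$ is in the $j$th layer and $p$ is a real polynomial of degree at most $j$, then $v\mapsto\exp(p(v)X_l)$ is polynomial.
\end{itemize}

By an \emph{$(s,\lambda)$-nilsequence} on $\Z^d$ we mean a function $v\mapsto F(g(v)\Gamma)$ of the following kind. The map $g$ is polynomial. The nilmanifold has degree at most $s$, dimension at most $\lambda$ and complexity at most $\exp\lambda$. The function $F:\mathsf G/\Gamma\to[-1,1]$ has Lipschitz constant at most $\exp\lambda$.

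\subsection{The inverse theorem}
For $F:[N]\to\mathbb R$, the Gowers norm $\|F\|_{U^s[N]}$ is
\[\|F1_{[N]}\|_{U^s(\Z/\widetilde N\Z)}\big/\|1_{[N]}\|_{U^s(\Z/\widetilde N\Z)}\]
for any $\widetilde N\ge2^sN$. The following is \cite[Theorem 1.2]{LSS1}, after taking a real or imaginary part and normalizing.

\begin{thm}[Leng--Sah--Sawhney]\label{LSS}
For each $s\ge2$ there is $C$ with the following property. Let $0<\eta<1/2$ and $\lambda=(2+\log(1/\eta))^C$. If $F:[N]\to[-1,1]$ and $\|F\|_{U^s[N]}\ge\eta$, then there is an $(s,\lambda)$-nilsequence $\psi$ on $\Z$ with $\E_{n\in[N]}F(n)\psi(n)\ge\exp(-\lambda)$.
\end{thm}

\section{Tiling theorems for nilsequences}\label{sec-tile}

The sides of $B_{\rho t}(d,L)$ have steps $\rho,\rho^2,\dots,\rho^d$. We therefore need to make many numbers $\alpha\rho^m$ small modulo $1$ at once, for exponents $m$ that grow with $d$.

\subsection{Weyl's inequality}

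\begin{lem}\label{Vino}
Let $0<\delta\le1$, $0<\ep\le\delta/16$ and $R\ge2/\delta$. If $\nt{\theta h}\le\ep$ for at least $\delta R$ integers $h\in[R]$, then $\nt{q\theta}\le32\ep/(\delta^2R)$ for some positive integer $q\le2/\delta$.
\end{lem}

\begin{proof}
Two of these integers differ by some $q\le2/\delta$, and then $\gamma=\nt{q\theta}\le2\ep$. We may assume that $\gamma>0$. Some residue class modulo $q$ contains at least $\delta R/q$ of the integers, and it has at most $2R/q$ members in $[R]$. Along this class, $\theta h$ lifts to a real progression of step $\pm\gamma$. The progression comes within $\ep$ of at most $2R\gamma/q+2$ integers, and does so for at most $4\ep/\gamma$ terms each time. Thus $\delta R/q\le8\ep R/q+8\ep/\gamma$, which gives $\gamma\le16\ep q/(\delta R)$.
\end{proof}

\begin{lem}\label{Weyl}
Let $m\ge1$, $0<\sigma\le1/2$, $K=\sigma^{-28^m}$ and $R\ge K^3$. If
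\[\big|\E_{r_1,\dots,r_m\in[R]}\,e\big(\beta(r_1+\dots+r_m)^m\big)\big|\ge\sigma,\]
then $\nt{q\beta}\le KR^{-m}$ for some positive integer $q\le K$.
\end{lem}

\begin{proof}
Put $\beta'=m!\,\beta$ and $\tau=\sigma^{2^m}$. Let $h_1,\dots,h_{m-1}$ be independent, each distributed as the difference of two independent elements of $[R]$. Apart from $m!\,r_1\cdots r_m$, every term of $(r_1+\dots+r_m)^m$ omits a variable. So \eqref{GCS} gives
\[\E_h\big|\E_{r\in[R]}\,e(\beta'h_1\cdots h_{m-1}r)\big|^2\ge\tau.\]
Consider the statement
\begin{itemize}
\item[$(*_j)$] for some positive integer $q\le K_j$, we have $\nt{q\beta'h_1\cdots h_j}\le K_jR^{j-m}$ with probability at least $1/K_j$.
\end{itemize}
Summing the geometric series proves $(*_{m-1})$ with $K_{m-1}=2/\tau$. Define $K_{j-1}=2^{11}K_j^3\le K_j^{14}$. Then $m!\,K_j\le K$ for all $j$, and in particular $R\ge128K_j^2$.

Assume $(*_j)$ for some $j\ge1$. With probability at least $1/(2K_j)$ in $h_1,\dots,h_{j-1}$, the inequality holds with probability at least $1/(2K_j)$ in $h_j$. Each value of $h_j$ has probability at most $1/R$, and the inequality is symmetric in $\pm h_j$. Hence it holds for at least $R/(8K_j)$ values $h_j\in[R]$. Lemma \ref{Vino} gives $q'\le16K_j$ with
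\[\nt{q'q\beta'h_1\cdots h_{j-1}}\le2^{11}K_j^3R^{j-1-m}.\]
Taking the most frequent $q'$ proves $(*_{j-1})$. The lemma follows from $(*_0)$.
\end{proof}

\subsection{Simultaneous approximation}

\begin{lem}\label{Schmidt}
There is an absolute constant $C$ with the following property. Let $\alpha_1,\dots,\alpha_n\in\mathbb R$, $m_1,\dots,m_n\in[m]$ and $0<\ep\le1/2$. Then there is a positive integer $\rho\le(n/\ep)^{(2n)^{Cm^2}}$ with $\nt{\alpha_i\rho^{m_i}}\le\ep$ for all $i$.
\end{lem}

\begin{proof}
We first treat the case in which every $m_i$ equals $m$. In this case we prove the bound $(n/\ep)^{A_0}$ with $A_0=C_0^mn^2$, for an absolute constant $C_0$.

Put $J=\lceil n/\ep\rceil^4$, $\sigma=\frac14(2J+1)^{-n}$ and $I=\Z^n\cap[-J,J]^n$. The function
\[\varphi(x)=\prod_{i=1}^n\cos^{2J}(\pi x_i)=\sum_{k\in I}\widehat\varphi(k)e(k\cdot x)\]
has nonnegative coefficients with sum $1$, and $\widehat\varphi(0)\ge4\sigma$. If $\nt{x_i}>\ep$ for some $i$, then $\varphi(x)\le\exp(-8J\ep^2)\le\sigma$.

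Given $q,R\in\N$, let $\rho=q(r_1+\dots+r_m)$, with independent uniform $r_i\in[R]$. Call $k\in I$ \emph{small} if $\nt{q^mk\cdot\alpha}\le\frac18(mR)^{-m}$, and \emph{minor} if $|\E\,e(\rho^mk\cdot\alpha)|\le\sigma$. For small $k$ this expectation has positive real part. So if every $k\in I$ is small or minor, then $\E\,\varphi(\rho^m\alpha)\ge3\sigma$, and some value of $\rho$ works.

To find such $q$ and $R$, put
\[K=\sigma^{-28^m},\qquad Z=(nJ)^n,\qquad W=8mnKZ,\qquad R_j=W^{n+3-j},\qquad q_0=1.\]
Suppose that we have $q_j$ and linearly independent $k_1,\dots,k_j\in I$ such that every $k\in I$ in their span is small for $(q_j,R_j)$. Suppose also that some $k_{j+1}\in I$ is neither small nor minor. It then lies outside the span. By Lemma \ref{Weyl}, there is $q'\le K$ with $\nt{q'q_j^mk_l\cdot\alpha}\le KR_j^{-m}$ for $l=j+1$. The same bound holds for $l\le j$, because these $k_l$ are small.

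Let $\Delta\le Z$ be the absolute value of a nonzero maximal minor of $(k_1,\dots,k_{j+1})$, and put $q_{j+1}=q_jq'\Delta$. By Cramer's rule, each $k\in I$ in the enlarged span satisfies $\Delta k=\sum a_lk_l$ with integers $|a_l|\le Z$. Therefore
\[\nt{q_{j+1}^mk\cdot\alpha}\le n(KZ)^mR_j^{-m}\le\tfrac18(mR_{j+1})^{-m}.\]
The process stops after at most $n$ steps. We obtain $\rho\le W^{2n+4}\le(n/\ep)^{A_0}$.

In general, suppose that the exponents up to $l$ can be handled with a number at most $V=(n/\ep)^{A_l}$. Choose $\rho'$ for the exponent $l+1$, with precision $\ep/V^m$. Then choose $\rho''\le V$ for the numbers $\alpha_i{\rho'}^{m_i}$ with $m_i\le l$. The product $\rho'\rho''$ handles the exponents up to $l+1$. Thus we may take $A_1=A_0$ and $A_{l+1}=3mA_0A_l$, so that $A_m\le(3mA_0)^m$.
\end{proof}

\subsection{Tilings}
A \emph{$(d,L)$-tile} is a translate of a box $B_{\rho t}(d,L)$ with $\rho\in\N$. We parametrize it by $v\mapsto x+v(\rho t)$, $v\in B(d,L)$. A tile of the parameter box corresponds to a tile again.

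\begin{prop}\label{tiling}
For each $s$ there is $C$ with the following property. Let $\lambda\ge2$, $d\le\lambda$, $L\ge2$ and $M\ge L^{\exp(C\lambda^3)}$, and put $\ep=\exp(-\lambda)$. Let $\psi_1,\dots,\psi_T$ be $(s,\lambda)$-nilsequences on $\Z^d$, where $T\le\exp\lambda$. Then all but an $\ep$-fraction of $B(d,M)$ can be partitioned into $(d,L)$-tiles, on each of which every $\psi_i$ has oscillation at most $\ep$.
\end{prop}

\begin{proof}
Constants depend only on $s$. Put $\ep'=\exp(-C'\lambda^2)$, with $C'$ large. We refine the box in $s^2$ rounds, through side lengths $M\ge M_1\ge\dots\ge M_{s^2}=L$, where $M_j=M_{j+1}^{\lceil\exp(C''\lambda^3)\rceil}$.

\medskip
\noindent\textbf{Step 1:} \emph{One round.} Suppose that we are given at most $T\lambda$ real homogeneous polynomials on $\Z^d$, with degrees in $[s]$, and that the next side length is $L'$. Substituting $v(\rho t)$ for $v$ multiplies the coefficient of $v_1^{\beta_1}\cdots v_d^{\beta_d}$ by $\rho^{\beta_1+2\beta_2+\dots+d\beta_d}$. There are at most $\exp(O(\lambda))$ coefficients, and the exponents lie in $[sd]$.

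By Lemma \ref{Schmidt}, there is $\rho\le{L'}^{\exp(O(\lambda^3))}$ for which every new coefficient lies within $\ep'((d+1)L')^{-s}$ of an integer. Each polynomial then becomes the sum of a polynomial with integer coefficients and a polynomial bounded by $\ep'$ on $B(d,L')$, without increase of degree. If $C''$ is large, the current side length is at least $d\rho^dL'/\ep'$. So all but an $\ep'$-fraction of the current box is partitioned into translates of $B_{\rho t}(d,L')$.

\medskip
\noindent\textbf{Step 2:} \emph{Polynomials.} Suppose that we are given at most $T\lambda$ real polynomials of degree at most $j\le s$. Their homogeneous parts of degree $j$ are unchanged by translation. After one round applied to these parts, each polynomial is, on each tile, the sum of an integer polynomial, a small polynomial and a polynomial of lower degree. Repeat the procedure on each tile with the polynomials of lower degree.

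After $s$ rounds, some of which may be trivial, each polynomial has the following form in the parameter of each tile:
\begin{equation}\label{split}
\kappa+\epsilon(v)+z(v).
\end{equation}
Here $\kappa\in[0,1)$, the polynomials $\epsilon$ and $z$ have degree at most $j$, the coefficients of $z$ are integers, and $|\epsilon|\le s\ep'$ on the tile.

\medskip
\noindent\textbf{Step 3:} \emph{Nilsequences.} We treat all $T$ polynomial maps $g$ together. We claim that after $(j-1)s$ rounds, on each tile,
\[g=b_1\cdots b_{j-1}\,g_j\,\gamma.\]
Here $\gamma$ takes values in $\Gamma$, and $g_j$ is polynomial with values in $\mathsf G_j$. Each $b_i$ is the ordered product of the factors $\exp((\kappa_l+\epsilon_l(v))X_l)$ over the $i$th layer, with $\kappa_l\in[0,1)$ and $|\epsilon_l|\le s\ep'$.

The claim is trivial for $j=1$. Given it for $j$, apply Step 2 to the coordinates of $g_j$ in the $j$th layer. Using \eqref{split}, form the products over this layer
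\[b_j=\prod_l\exp((\kappa_l+\epsilon_l)X_l),\qquad\gamma_j=\prod_l\exp(z_lX_l).\]
Then $g_{j+1}=b_j^{-1}g_j\gamma_j^{-1}$ is polynomial with values in $\mathsf G_{j+1}$, and $\gamma_j$ takes values in $\Gamma$. This proves the claim for $j+1$.

At the end $g(v)\Gamma=b_1\cdots b_s\Gamma$, and the coordinates of $b_1\cdots b_s$ are the numbers $\kappa_l+\epsilon_l(v)$. By Lemma \ref{Lip}, each $\psi_i$ has oscillation at most $\ep'\exp(O(\lambda^2))$ on each tile. The discarded fraction is at most $s^2\ep'$. Both are at most $\ep$ when $C'$ is large.
\end{proof}

\section{Dense models on a box}\label{sec-model}

Fix $s\ge2$. Constants in this section depend only on $s$. Let $B=B(d,M)$, and extend functions on $B$ by zero to $\Z^d$. Define
\[\|F\|_\square=\sup\Big|\E_{v_1,\dots,v_s\in B}\,F(z+v_1+\dots+v_s)\prod_{i=1}^sb_i(v_1,\dots,v_s)\Big|.\]
The supremum is over $z\in\Z^d$ and over $1$-bounded functions $b_i$ that do not depend on $v_i$.

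\begin{lem}\label{inverse}
There is $C$ with the following property. Let $0<\eta<1/2$ and $\lambda=(d+2+\log(1/\eta))^C$. If $F:B\to[-1,1]$ and $\|F\|_\square>\eta$, then there is an $(s,\lambda)$-nilsequence $\psi$ on $\Z^d$ with $\E_{v\in B}F(v)\psi(v)\ge\exp(-\lambda)$.
\end{lem}

\begin{proof}
Choose $z$ and $b_i$ for which the average exceeds $\eta$ in absolute value. All the points $z+v_1+\dots+v_s$ then lie in the cube $(-sM,(s+1)M)^d$. Put
\[W=(2s+1)M,\qquad N=W^d,\qquad\iota(v)=\sum_jv^{(j)}W^{j-1},\]
where the $v^{(j)}$ are the coordinates of $v$. The homomorphism $\iota$ is injective on the cube, and $|\iota|<2N$ there.

Define $\widetilde F$ on $\Z/\widetilde N\Z$, where $\widetilde N=2^{s+1}N$, by setting $\widetilde F(1+\iota(v))=F(v)$ for $v\in B$ and $\widetilde F=0$ elsewhere. It is supported in $[N]$, and $\widetilde F(1+\iota(v))=F(v)$ throughout the cube.

Extend the average from $\iota(B)^s$ to $(\Z/\widetilde N\Z)^s$. Since $s\ge2$, the indicator of $\iota(B)$ in the $i$th variable can be absorbed into some $b_{i'}$ with $i'\ne i$. By \eqref{GCS},
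\[\eta\le(\widetilde N/M^d)^s\|\widetilde F\|_{U^s(\Z/\widetilde N\Z)}\le\exp(O(d))\|\widetilde F\|_{U^s[N]}.\]
Apply Theorem \ref{LSS}, and compose the resulting nilsequence with $1+\iota$. As $N\ge|B|$, the correlation does not decrease.
\end{proof}

\begin{prop}\label{model}
There is $C$ with the following property. Let $0<\eta<1/2$, $L\ge2$ and
\[M\ge L^{\exp((d+2+\log(1/\eta))^C)}.\]
Let $0\le\sigma\le1$, and suppose that $f:B\to[0,1]$ has mean at most $\sigma$ on every $(d,L)$-tile contained in $B$. Then there is $g:B\to[0,\sigma]$ with $\|f-g\|_\square\le\eta$.
\end{prop}

\begin{proof}
Suppose not. Take $\lambda$ from Lemma \ref{inverse} and put $\theta=\exp(-\lambda)$. Let $\Psi$ be the set of restrictions to $B$ of $(s,\lambda)$-nilsequences, and write $\langle F,F'\rangle=\E_BFF'$. For each $g:B\to[0,\sigma]$ there is $\psi\in\Psi$ with $\langle f-g,\psi\rangle\ge\theta$. By the minimax theorem, there is one function $\varphi$ in the closed convex hull of $\Psi$ with $\langle f-g,\varphi\rangle\ge\theta$ for all such $g$.

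Approximate $\varphi$ by a finite convex combination, and sample $T=\lceil64/\theta^2\rceil$ of its terms independently. The expected $L^2$ error from sampling is at most $T^{-1/2}$. So there is an average $\varphi'$ of $T$ members of $\Psi$ with $\E_B|\varphi-\varphi'|\le\theta/4$. Taking $g=\sigma1_{\{\varphi'>0\}}$ and using $f\ge0$, we get
\[\langle f-\sigma,\varphi'_+\rangle\ge\langle f-g,\varphi'\rangle\ge3\theta/4,\qquad\text{where }\varphi'_+=\max(\varphi',0).\]

Apply Proposition \ref{tiling} with $2\lambda+5$ in place of $\lambda$. All but a $(\theta/4)$-fraction of $B$ is partitioned into $(d,L)$-tiles on which $\varphi'_+$ has oscillation at most $\theta/4$. On each tile, $f-\sigma$ has nonpositive mean. Since $\varphi'_+\ge0$, it follows that $\langle f-\sigma,\varphi'_+\rangle\le\theta/2$. This is a contradiction.
\end{proof}

\section{Uniformity norms for polynomials over $\Z[t]$}\label{sec-control}

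In the next proposition, the lower-order coefficients of the $P_i$ may have any degree and any size. They affect neither the bound nor the box $K$.

\begin{prop}\label{control}
For all $k,D,a\in\N$ there are integers $s\ge2$ and $C\ge3$ with the following property. Given $d\ge1$, integers $M,H\ge2$ and a monomial $w$, put
\begin{gather*}
Q=(H^C)!,\qquad M'=(dMQ^d)^C,\\
K=B_{Qw^D}(d,M),\qquad Y=B_w(Dd,M').
\end{gather*}
Let $P_1,\dots,P_k\in\Z[t][y]$ have degree at most $D$ in $y$ and constant terms in $\R$. Suppose that, for $i\ne j$, the difference $P_i-P_j$ is nonconstant in $y$ and its leading coefficient is an integer in $[-a,a]$. Let $G$ be a finite abelian group with a homomorphism $\R\to G$. Then for all $f_1,\dots,f_k:G\to[-1,1]$ and $W:\R\to[-1,1]$,
\[\Big|\E_{x\in G}\E_{y\in Y}\,W(y)\prod_{i=1}^kf_i(x+P_i(y))\Big|\le C\Big(\min_i\|f_i\|_{U^s(K)}+\frac1H\Big)^{1/C}.\]
\end{prop}

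\begin{proof}
The case $k=1$ is trivial. Let $k\ge2$. By symmetry it is enough to prove the bound with $f=f_1$. Implied constants depend only on $k,D,a$, and $C$ will be a large multiple of $3$.

Put $Z=(dMQ^d)^3$ and $Y_n=B_w(Dd,Z^n)$, so that $Y=Y_{C/3}$. By (B1), translation by plus or minus an element of $Y_{n-1}$ moves $Y_n$ by $1/H$. So does translation by $hw$ with $h\in[H]$.

\medskip
\noindent\textbf{Step 1:} \emph{Reduction to linear polynomials.}

Let $\mathbf h$ be a list of variables. Call a polynomial in $\Z[t][\mathbf h][y]$ \emph{good} if it is nonconstant in $y$ and its leading coefficient in $y$, regarded as a polynomial in $\mathbf h$, has at least one coefficient in $\Z\setminus\{0\}$. In this step, degrees and leading coefficients refer to $y$.

We maintain a finite set $\mathcal Q$ of polynomials whose pairwise differences are good. It has a distinguished member $q_1$ and a base member $q_*$, chosen so that $\deg(q_1-q_*)$ is the largest degree of any difference. We associate with it an expression
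\[\Xi=\E_{\mathbf h}\Big|\E_x\E_{y\in Y}\,W_{\mathbf h}(y)\prod_{q\in\mathcal Q}f_{q,\mathbf h}\big(x+q(y,\mathbf hw)\big)\Big|.\]
The entries of $\mathbf h$ range over $[H]$, and $\mathbf hw$ is obtained by multiplying each of them by $w$. All the functions are $1$-bounded, and $f_{q_1,\mathbf h}=f$. Initially $\mathcal Q=\{P_1,\dots,P_k\}$, $q_1=P_1$ and the list $\mathbf h$ is empty. A suitable $q_*$ exists because the degree of a difference satisfies the ultrametric inequality.

Suppose that $\deg(q_1-q_*)\ge2$, and write $\tilde q=q-q_*$. Translate $x$ by $-q_*$. Replace $y$ by $y+hw$ with $h\in[H]$, and apply Cauchy--Schwarz in $(x,y)$ to remove $f_{q_*,\mathbf h}$. This gives $\Xi^2\le\Xi'+O(1/H)$. The expression $\Xi'$ has two new variables $h,h'$, and its polynomials are
\[\tilde q(y+h),\quad\tilde q(y+h')\qquad(q\in\mathcal Q\setminus\{q_*\}).\]
If $\tilde q$ is linear, these two polynomials differ by a quantity free of $y$. In that case we merge their functions and keep only the first polynomial. Call the resulting set $\mathcal Q'$. Its distinguished member is $\tilde q_1(y+h)$, whose function is still $f$.

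The differences in $\mathcal Q'$ are good. For two members with the same new variable, the leading coefficient is that of $q-q'$. Now consider $\tilde q(y+h)-\tilde q'(y+h')$, and put $n=\max(\deg\tilde q,\deg\tilde q')\ge2$.
\begin{itemize}
\item If $\deg(q-q')=n$, then the leading coefficient is again that of $q-q'$.
\item Otherwise $\tilde q$ and $\tilde q'$ both have degree $n$, with the same leading coefficient $\gamma$. The $y^n$ terms cancel, and the coefficient of $y^{n-1}$ is $n\gamma(h-h')$ plus terms free of $h$ and $h'$. Since $q-q_*$ is good, so is this difference.
\end{itemize}

As the new base, take a member of $\mathcal Q'$ of least degree, and among those, one whose difference from the distinguished member has the largest degree. The distinguished member has maximal degree in $\mathcal Q'$. So the required property of the base holds, whether or not all members have the same degree.

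Define the weight of $(\mathcal Q,q_*)$ to be $(n_D,\dots,n_1)$, where $n_j$ counts the distinct leading coefficients of the $\tilde q$ of degree $j$. The members of $\mathcal Q'$ have the same degrees and leading coefficients as the $\tilde q$. Subtracting a member of least degree lowers the count in that degree and leaves the higher counts unchanged. So the weight decreases lexicographically. The size of $\mathcal Q$ at most doubles in each step, and K\"onig's lemma therefore bounds the number of steps in terms of $k$ and $D$.

At the end all differences are linear. Translating $x$ once more, we may write
\[\Xi=\E_{\mathbf h}\Big|\E_x\E_{y\in Y}\,W_{\mathbf h}(y)f(x)\prod_{i=1}^lb_{i,\mathbf h}\big(x+c_i(\mathbf hw)y\big)\Big|,\qquad1\le l=O(1).\]
Each $c_i\in\Z[t][\mathbf h]$ has degree at most $D-1$ in $\mathbf h$, because the total degree in $(y,\mathbf h)$ never exceeds $D$. For some multi-index $\alpha_i$, the coefficient of $\mathbf h^{\alpha_i}$ in $c_i$ is a nonzero integer $\gamma_i=O(1)$.

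Apply Lemma \ref{CS} with $\xi=(x,y)$ and $\ell(\xi)=x$. For $b_{i,\mathbf h}$ use the translations $(c_i(\mathbf hw)v,-v)$, and for $W_{\mathbf h}$ use $(c_1(\mathbf hw)v,0)$, where $v\in Y_{C/3-1}$. We obtain
\begin{equation}\label{linear}
\Xi\le\E_{\mathbf h}\|f\|_{S_1,S_1,S_2,\dots,S_l}+O(1/H),\qquad S_i=c_i(\mathbf hw)Y_{C/3-1}.
\end{equation}

\medskip
\noindent\textbf{Step 2:} \emph{Concatenation.}

Let $\mathbf h^{(1)},\mathbf h^{(2)},\dots$ be independent copies of $\mathbf h$. A \emph{direction} is a nonempty finite set $\tau$ of pairs $(i,\mu)\in[l]\times\N$ with distinct second entries. Let $S_\tau^n$ be the law of
\[\sum_{(i,\mu)\in\tau}c_i(\mathbf h^{(\mu)}w)\,v_\mu,\qquad\text{with independent }v_\mu\in Y_n.\]
For a list $\mathcal T=(\tau_1,\dots,\tau_j)$ of directions, let $N(\mathcal T,n)$ be the average of $\|f\|_{S^n_{\tau_1},\dots,S^n_{\tau_j}}$ over the $\mathbf h^{(\mu)}$. Let $\tau_1',\dots,\tau_j'$ be obtained by shifting all the second entries to unused ones. Put
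\[\mathcal T'=(\tau_2,\dots,\tau_j,\ \tau_1\cup\tau_1',\dots,\tau_1\cup\tau_j').\]
We claim that
\begin{equation}\label{concat}
N(\mathcal T,n)^{2^{j+1}}\le N(\mathcal T',n-1)+O_{\mathcal T}(1/H).
\end{equation}

Let $\delta_i$ be the difference of two independent samples from $S^n_{\tau_i}$, and let
\[\varphi(x)=\E_\delta\prod_{\omega\ne0}f(x+\omega\cdot\delta).\]
The $2^j$th power of the box norm equals $\E_xf(x)\varphi(x)$. By H\"older's inequality and Cauchy--Schwarz in $x$, the left side of \eqref{concat} is at most the average, over all the $\mathbf h^{(\mu)}$, of
\[\E_x\E_{\delta,\delta'}\prod_{\omega\ne0}f(x+\omega\cdot\delta)\prod_{\omega\ne0}f(x+\omega\cdot\delta').\]
Here $\delta'$ is defined in the same way from $\tau_1',\dots,\tau_j'$.

We apply Lemma \ref{CS}. Let $\xi$ consist of $x$ and all the elements of $Y_n$ that define $\delta$ and $\delta'$, and let $\ell(\xi)=x+\delta_1$. One of the factors is $f(\ell(\xi))$. We sort the others into groups. In each case, the translation is realized by adding or subtracting independent elements of $Y_{n-1}$.
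\begin{itemize}
\item Every other factor in the first product has $\omega_i=1$ for some $i\ge2$. It is fixed when $x$ increases and $\delta_i$ decreases by the same sample from $S^{n-1}_{\tau_i}$. This changes $\ell(\xi)$ by that sample.
\item Every factor in the second product has $\omega_i=1$ for some $i\ge1$. It is fixed when $x$ increases and $\delta_i'$ decreases by the same sample from $S^{n-1}_{\tau_i'}$, while $\delta_1$ increases by an independent sample from $S^{n-1}_{\tau_1}$. This changes $\ell(\xi)$ by a sample from $S^{n-1}_{\tau_1\cup\tau_i'}$.
\end{itemize}
This proves \eqref{concat}.

Let $\nu$ be the number of monomials in $\mathbf h$ of degree at most $D-1$. Start from the list in \eqref{linear}. Apply \eqref{concat} repeatedly, always taking $\tau_1$ of least cardinality. Each application replaces a shortest direction by longer ones. After $O(1)$ applications, every direction has at least $l\nu$ elements. If $C$ is large, the level $n$ is still at least $1$.

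\medskip
\noindent\textbf{Step 3:} \emph{Passing to $K$.}

Each direction $\tau$ in the final list contains $\nu$ pairs $(i,\mu)$ with the same $i$. Evaluate the $\nu$ monomials at these $\nu$ independent points $\mathbf h^{(\mu)}$. The determinant $\Delta$ of the resulting matrix is a nonzero polynomial in the points. By the Schwartz--Zippel lemma, it is nonzero with probability $1-O(1/H)$.

When $\Delta\ne0$, Cramer's rule gives integers $\lambda_\mu$ such that $\sum_\mu\lambda_\mu(\mathbf h^{(\mu)})^\beta$ equals $\Delta$ for $\beta=\alpha_i$, and equals $0$ for every other monomial. Thus
\[\sum_\mu\lambda_\mu\,c_i(\mathbf h^{(\mu)}w)=\Delta\gamma_i\,w^{|\alpha_i|}.\]
All the other coefficients of $c_i$ have disappeared. For large $C$ we have $|\lambda_\mu|\le H^C$ and $|\Delta\gamma_i|\le H^C$, so $\Delta\gamma_i$ divides $Q$.

Let $z\in K$. Since $|\alpha_i|\le D-1$, the quotient $z'=z/(\Delta\gamma_iw^{|\alpha_i|})$ has the form $v(w)$, where $v\in\R$, $\deg v\le Dd$ and $\|v\|\le dMQ^d$. So translation by $\lambda_\mu z'$ moves $Y_n$ by $1/H$. Adding $\lambda_\mu z'$ to each of the corresponding $v_\mu$ changes a sample from $S_\tau^n$ by exactly $z$.

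Let the final list be $\tau_1,\dots,\tau_j$, and assume that all $j$ determinants are nonzero. Apply Lemma \ref{CS} to the definition of $\|f\|^{2^j}_{S^n_{\tau_1},\dots,S^n_{\tau_j}}$, taking for $f(\ell(\xi))$ the factor with $\omega=0$. The factors with $\omega_i=1$ are fixed when the sample $v_i^0$ is changed by $z\in K$ in the way just described. Hence
\[\|f\|^{2^j}_{S^n_{\tau_1},\dots,S^n_{\tau_j}}\le\|f\|_{U^j(K)}+O(1/H).\]
Take $s\ge2$ to be an upper bound for $j$. Combining the three steps proves the proposition.
\end{proof}

\section{The proof of Theorem D}\label{sec-D}

We use induction on $m$. If $m=1$, then $\P=\{x_1\}$. We take $d^*=d$, $L^*=a_1M$, $\mathbf u=0$ and $w=t$, and apply the pigeonhole principle.

Let $m\ge2$. Write
\[\P=\P'\cup\{x_m+f_1,\dots,x_m+f_k\},\]
where the $f_i$ are distinct and $\P'$ is a triangular system in $x_1,\dots,x_{m-1}$. The vector $\mathbf a'=(a_1,\dots,a_{m-1})$ is admissible for $\P'$. Let $C_0$ be the corresponding constant. Let $D$ bound the degrees in $\P$, and let $q$ be a common denominator of the coefficients that divides every $a_i$. All constants below depend only on $\P$ and $\mathbf a$.

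For $\mathbf u\in(q\R)^{m-1}$, the polynomials
\begin{equation}\label{Pi}
P_i(y)=f_i(\mathbf u+y\mathbf a'),\qquad1\le i\le k,
\end{equation}
lie in $\Z[t][y]$ and have constant terms in $\R$. By admissibility, each difference $P_i-P_j$ with $i\neq j$ is nonconstant, and its leading coefficient is an integer that does not depend on $\mathbf u$. So Proposition \ref{control} applies, with $s$ and $C$ independent of $\mathbf u$. We use this $s$ in Section \ref{sec-model}.

\medskip
\noindent\textbf{Step 1:} \emph{The choice of parameters.}

Put
\[\eta=r^{-C_0},\qquad c=\frac1{8k},\qquad H=r^{C_1},\qquad\ep=\frac1H,\]
where $C_1$ is a large integer. Let $Q$ be as in Proposition \ref{control}. Let $n_*=O(r\log r)$ be the least integer with $(1+c/2)^{n_*}>(4/\eta)^r$.

Start from $(d_0,L_0)=(d,M)$. Given $(d_n,L_n)$, define the following in turn.
\begin{enumerate}
\item $M_n$ is the least side length allowed by Proposition \ref{model} for dimension $d_n$, tiles of side $L_n$ and accuracy $(s+1)^{-d_n}H^{-2^s}$.
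\item $M_n'$ is the number $M'$ of Proposition \ref{control} for $(d_n,M_n,H)$.
\item $(d_n^*,L_n^*)$ is given by the induction hypothesis for $(r,Dd_n,M_n')$.
\item $V_n=q^{d_n^*}L_n^*$, \ $d_{n+1}=Dd_n^*$ \ and \ $L_{n+1}=(Hd_n^*V_n)^{2D+2}$.
\end{enumerate}

We have $d_{n+1}\le D^2d_n\exp(r^{C_0})$. Hence all the dimensions with $n\le n_*$ are at most $\Lambda=d\exp(r^{C_2})$, for a suitable $C_2$. Also $\log Q\le r^{O(1)}$. Therefore each term of the sequence $L_n,M_n,M_n',L_n^*,L_{n+1}$ is at most the preceding one raised to the power $\exp(\Lambda^{O(1)})$. It follows that
\[d^*=d_{n_*},\qquad L^*=L_{n_*}\]
satisfy the bounds of the theorem.

\medskip
\noindent\textbf{Step 2:} \emph{The potential.}

Fix an $r$-colouring of $\Omega=B(d^*,L^*)$, and regard its classes as subsets of $\R$. We construct boxes
\[\Omega=X_{n_*}\supseteq X_{n_*-1}\supseteq\cdots,\qquad X_n=B_{w_n}(d_n,L_n),\]
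where the $w_n$ are monomials and $w_{n_*}=t$. For a colour class $A$, let $\delta_n(A)$ be the largest density of $A$ on a translate of $X_n$ in $\R$. Put
\[\Pi_n=\prod_A\max(\delta_n(A),\eta/4).\]
Then $(\eta/4)^r\le\Pi_n\le1$.

\medskip
\noindent\textbf{Claim:} \emph{Suppose that $X_{n+1}$ has been chosen, with $n\ge0$. Then either the conclusion of Theorem D holds, or $X_n\subseteq X_{n+1}$ can be chosen with $\Pi_n\ge(1+c/2)\Pi_{n+1}$.}
\medskip

By the choice of $n_*$, the second alternative cannot occur $n_*$ times. So the theorem follows from the Claim, which we prove in the remaining steps. Write $\tau=w_{n+1}$.

\medskip
\noindent\textbf{Step 3:} \emph{The first $m-1$ variables.}

Colour $v\in B(d_n^*,L_n^*)$ by the colour of $v(q\tau)\in X_{n+1}$. Apply the induction hypothesis to this colouring, and then substitute $qt$ for $t$. We obtain a colour class $A$, a point $\mathbf u\in(q\R)^{m-1}$ and a monomial $w$ such that
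\[Y=B_w(Dd_n,M_n')\subseteq B(d_n^*,V_n),\]
and such that the set
\[\mathcal Y=\{y\in Y:\ p(\mathbf u+y\mathbf a')\in A'\text{ for all }p\in\P'\}\]
has density at least $\eta$ in $Y$. Here $A'=\{v\in\R:v(\tau)\in A\}$. Moreover, there is $y\in Y$ with $u_i+a_iy\in B(d_n^*,V_n)$ for all $i<m$.

It follows that $\deg u_i\le d_n^*$ and $\|u_i\|=O(d_n^*V_n)$. Define the $P_i$ by \eqref{Pi}. By the choice of $d_{n+1}$ and $L_{n+1}$,
\begin{equation}\label{small}
\begin{gathered}
\text{for }y\in Y,\text{ the elements }y,\ a_my\text{ and }P_i(y)\text{ have}\\
\text{degree at most }d_{n+1}\text{ and norm at most }\ep L_{n+1}/2.
\end{gathered}
\end{equation}
Put $K=B_{Qw^D}(d_n,M_n)$, so that $K\subseteq Y$. Also put $\sigma=\delta_{n+1}(A)$.

\medskip
\noindent\textbf{Step 4:} \emph{Two ways to increase the potential.}

Suppose that $w'$ is a monomial with $B_{w'}(d_n,L_n)\subseteq Y$, and that we take $w_n=w'(\tau)$. Then $X_n\subseteq X_{n+1}$. By \eqref{small}, (B1) and (B2), we have $\delta_n(A_1)\ge\delta_{n+1}(A_1)-\ep$ for every colour class $A_1$. If in addition
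\begin{equation}\label{gain}
\delta_n(A)\ge(1+c)\max(\sigma,\eta/4),
\end{equation}
then
\[\Pi_n\ge(1+c)(1-4\ep/\eta)^r\,\Pi_{n+1}\ge(1+c/2)\Pi_{n+1},\]
provided that $C_1$ is large. There are two situations in which we can arrange \eqref{gain}.

First suppose that $\sigma<\eta/4$. Since $x_1\in\P'$, the set $A'$ has density at least $\eta$ on $u_1+a_1Y$. Take $w'=a_1w$. Every element of $B_{w'}(d_n,L_n)$ lies in $Y$, and has the form $a_1v(w)$ with $\deg v\le d_n$ and $\|v\|\le d_nL_na_1^{d_n}\le\ep M_n'$. By (B1) and (B2), $A'$ has density at least $\eta-\ep\ge\eta/2$ on a translate of this box. This gives \eqref{gain}.

Now assume that $\sigma\ge\eta/4$. Choose $x_0\in\R$ such that $A$ has density $\sigma$ on $x_0+X_{n+1}$, and put
\[A''=\{v\in\R:\ x_0+v(\tau)\in A\},\qquad\sigma'=\min(1,(1+c)\sigma).\]
Suppose that, for some $\rho\in\N$, the set $A''$ has density greater than $\sigma'$ on a translate of $B_{\rho Qw^D}(d_n,L_n)$ that is contained in a translate of $K$. Then $\sigma'=(1+c)\sigma$, and the box itself is contained in $K$. So $w'=\rho Qw^D$ gives \eqref{gain}.

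\medskip
\noindent\textbf{Step 5:} \emph{Counting.}

We may now assume that $\sigma\ge\eta/4$ and that there is no translate as in the last paragraph. We show that the conclusion of the theorem holds.

Let $\kappa$ be the coefficient of the monomial $Qw^D$. As $K\subseteq B(d_n^*,V_n)$, we have $M_n\kappa^{d_n}\le2V_n$. Let $L$ be the largest multiple of $M_n\kappa^{d_n}$ that is at most $L_{n+1}$. Then $L\ge(1-\ep/d_{n+1})L_{n+1}$, and so $A''$ has density at least $\sigma-\ep$ on $B(d_{n+1},L)$. Identify this box with the finite group
\[G=\R/(L\R+t^{d_{n+1}}\R),\]
and let $f:G\to\{0,1\}$ be the indicator of $A''$.

By the choice of $L$, the box $B(d_{n+1},L)$ is partitioned exactly into translates of $K$. Parametrize each of them by $B(d_n,M_n)$, through the substitution $t\mapsto Qw^D$. By our assumption, Proposition \ref{model} applies to $f$ on each translate, with $\sigma'$ in place of $\sigma$. Putting the resulting functions together gives $g:G\to[0,\sigma']$.

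We claim that
\begin{equation}\label{close}
\|f-g\|_{U^s(K)}\le\ep.
\end{equation}
In the definition of this norm, fix $x$ and the variables $v_i^1$. What remains is an average of $(f-g)(x+v_1^0+\dots+v_s^0)$ against $1$-bounded functions, each of which omits one of the variables. In the parameter space $\Z^{d_n}$, the function $v\mapsto(f-g)(x+v(Qw^D))$ is a sum of translates of the errors in Proposition \ref{model}. They are supported on disjoint translates of $B(d_n,M_n)$. At most $(s+1)^{d_n}$ of these supports meet the range of the sum of the $s$ variables. So the average is at most $H^{-2^s}$ in absolute value, which proves \eqref{close}.

In particular, $\E g\ge\sigma-2\ep\ge(1-2c)\sigma'$. Since $g\le\sigma'$, we have $g\ge\sigma'/2$ outside a set of density at most $4c=1/(2k)$. For each fixed $y$, the union bound shows that $g(x+P_i(y))\ge\sigma'/2$ for all $i$, for at least half of the $x\in G$. As $\sigma'\ge\eta/4$, we get
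\[\E_{x\in G}\E_{y\in Y}\,1_{\mathcal Y}(y)\prod_{i=1}^kg(x+P_i(y))\ge\frac\eta2\Big(\frac\eta8\Big)^k=:4\eta'.\]
Replace $g$ by $f$ in one factor at a time, using Proposition \ref{control} and \eqref{close}. The total error is $O(\ep^{1/C})$, which is at most $\eta'$ when $C_1$ is large.

By \eqref{small}, each $x+P_i(y)$ leaves $B(d_{n+1},L)$ with probability at most $\ep$. So, with probability at least $2\eta'$ over $x\in B(d_{n+1},L)$ and $y\in Y$, we have in $\R$
\begin{equation}\label{event}
y\in\mathcal Y\qquad\text{and}\qquad x+P_i(y)\in A''\quad(1\le i\le k).
\end{equation}

Replace $x$ by $x+a_my$. Then replace $y$ by $y+y'$, where $y'$ is uniform in $B_w(d,M)\subseteq Y$. By \eqref{small} and (B1), each replacement changes the probability by at most $\ep$. Hence we can fix $x$ and $y$ so that, for at least an $\eta'$-fraction of the $y'$, the pair $(x+a_m(y+y'),\,y+y')$ satisfies \eqref{event}. Put
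\[\widetilde{\mathbf u}=\big((\mathbf u+y\mathbf a')(\tau),\ x_0+(x+a_my)(\tau)\big)\in\R^m,\qquad\widetilde w=w(\tau).\]
For each of these $y'$, we have $p(\widetilde{\mathbf u}+y'(\tau)\mathbf a)\in A$ for all $p\in\P$. The elements $y'(\tau)$ belong to $B_{\widetilde w}(d,M)\subseteq X_{n+1}\subseteq\Omega$, and $\eta'\ge r^{-O(1)}$. This is the conclusion of the theorem. The Claim, and with it Theorem D, is proved. \qed

\section{Combinatorial and dynamical consequences}\label{sec-cons}

\subsection{The proof of Theorem A}
Fix an admissible $\mathbf a$, and let $D$ bound the degrees in $\P$. Apply Theorem D with $d=1$ and $M=\lfloor D|\P|^2r^C\rfloor+2$. For $v\in B(d^*,L^*)$,
\[0\le v(q)\le d^*L^*q^{d^*}\le\exp_3(r^{C'}),\]
where $C'$ depends only on $\P$ and $q$. Let $N\ge\exp_3(r^{C'})$, and let $[N]$ be $r$-coloured. Give each nonzero $v\in B(d^*,L^*)$ the colour of $v(q)$, and give $0$ any colour.

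We obtain $A$, $\mathbf u$, $w$ and more than $D|\P|^2$ elements $y\in B_w(1,M)$ for which $p(\mathbf u+y\mathbf a)\in A$ for all $p\in\P$. The integers $y(q)$ are distinct.

For distinct $p,p'\in\P\cup\{0\}$, admissibility shows that $n\mapsto(p-p')(\mathbf u(q)+n\mathbf a)$ is a nonzero polynomial of degree at most $D$. There are at most $|\P|^2$ unordered pairs $p,p'$. So for one of our elements $y$, the integer $y(q)$ is a root of none of these polynomials.

The values of $\P$ at $\mathbf u(q)+y(q)\mathbf a$ are then distinct elements of $[N]$ of one colour. They are multiples of $q$, and they include the coordinates of this point. \qed

\subsection{The proof of Theorem B}
The columns condition gives a partition $I_1,\dots,I_J$ of $[k]$ and rational vectors $\mathbf b^{(1)},\dots,\mathbf b^{(J)}\in\ker\mathsf A$ such that $\mathbf b^{(j)}$ equals $1$ on $I_j$ and $0$ on $I_{j'}$ for $j'>j$. Since $\mathsf A$ has rank $l$, there is a vector $\mathbf F$ of rational polynomials in $\mathbf y$, vanishing at the origin, with $\mathsf A\mathbf F=(P_1,\dots,P_l)^{\mathsf T}$. Then
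\[\mathbf x=z_1\mathbf b^{(1)}+\dots+z_J\mathbf b^{(J)}+\mathbf F(\mathbf y)\]
solves the system. For $i\in I_j$, its $i$th entry is $z_j$ plus a polynomial in $z_{j+1},\dots,z_J$ and $\mathbf y$ with no constant term. These entries, together with the variables taken in the order $y_1,\dots,y_n,z_J,\dots,z_1$, form a triangular system. Apply Theorem A. \qed

\subsection{The proof of Theorem C}
For (1), colour $n\in[N]$ by the least $i\in[r]$ with $b+n+i\in S$, and apply Theorem A. For (2), apply (1) with $b=0$ and $S=\{n\in\Z:T^nx\in U\}$. \qed

\medskip
Taking $\P=\{x_1,x_2,x_2+p_1(x_1),\dots,x_2+p_k(x_1)\}$ in (2), we see that the set \eqref{returns} contains $(i+u_2,u_1)$. This answers Question \ref{q2}.

\section{Some open questions}\label{sec-open}

One exponential in Theorem A comes from the dimension $\exp(r^{O(1)})$ of the first box.

\begin{ques}
Does Theorem A hold with $\exp\exp(r^C)$ in place of $\exp_3(r^C)$?
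\end{ques}

Our constant $C$ depends on $\P$ through the PET induction and through the inverse theorem, and we have made no attempt to estimate it.

\begin{ques}
Is there a bound of fixed tower height in $r$, $m$, $|\P|$ and the degrees and heights of the members of $\P$ together?
\end{ques}

Huang, Shao and Ye end \cite{HSY} with questions about commuting transformations. The quantitative counterpart is the following.

\begin{ques}
Does Theorem C have an analogue, with a tower of fixed height, for polynomial configurations in minimal $\Z^k$-systems?
\end{ques}

Our method does not apply here. Already for the corner $\{(0,0),(n,0),(0,n)\}$, the relevant averages are not controlled by the Gowers norms of the whole group.

\begin{thebibliography}{99}

\bibitem{AS} D. Altman and M. Sawhney, \textit{On polynomial progressions via transference}, arXiv:2506.13010.

\bibitem{Be} V. Bergelson, \textit{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

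\bibitem{BH} V. Bergelson and N. Hindman, \textit{Partition regular structures contained in large sets are abundant}, J. Combin. Theory Ser. A \textbf{93} (2001), 18--36.

\bibitem{BJM} V. Bergelson, J. H. Johnson Jr. and J. Moreira, \textit{New polynomial and multidimensional extensions of classical partition results}, J. Combin. Theory Ser. A \textbf{147} (2017), 119--154.

\bibitem{BL} V. Bergelson and A. Leibman, \textit{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem{BM} V. Bergelson and R. McCutcheon, \textit{An ergodic IP polynomial Szemer\'edi theorem}, Mem. Amer. Math. Soc. \textbf{146} (2000), no.~695.

\bibitem{BGS} B. Bychawski, B. G{\l}owacki and I. Spyrydonov, \textit{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.

\bibitem{CP} J. Chapman and S. Prendiville, \textit{On the Ramsey number of the Brauer configuration}, Bull. Lond. Math. Soc. \textbf{52} (2020), 316--334.

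\bibitem{De} W. Deuber, \textit{Partitionen und lineare Gleichungssysteme}, Math. Z. \textbf{133} (1973), 109--123.

\bibitem{DFKS} S. Donoso, A. Ferr\'e Moragues, A. Koutsogiannis and W. Sun, \textit{Decomposition of multicorrelation sequences and joint ergodicity}, Ergodic Theory Dynam. Systems \textbf{44} (2024), 432--480.

\bibitem{FG} H. Furstenberg and E. Glasner, \textit{Subset dynamics and van der Waerden's theorem}, Contemp. Math. \textbf{215} (1998), 197--203.

\bibitem{G00} W. T. Gowers, \textit{Arithmetic progressions in sparse sets}, Current Developments in Mathematics 2000, Int. Press, 2001, 149--196.

\bibitem{G01} W. T. Gowers, \textit{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{G10} W. T. Gowers, \textit{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

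\bibitem{GT09} B. Green and T. Tao, \textit{New bounds for Szemer\'edi's theorem, II: A new bound for $r_4(N)$}, Analytic Number Theory, Cambridge Univ. Press, 2009, 180--204.

\bibitem{GT12} B. Green and T. Tao, \textit{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem{HSY} W. Huang, S. Shao and X. Ye, \textit{Topological dynamical systems induced by polynomials and combinatorial consequences}, arXiv:2301.07873.

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \textit{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{KGRW} I. Kumthekar, W. Gasarch, W. Regli and I. Whitehouse, \textit{Exact values and bounds for four color quadratic polynomial van der Waerden numbers}, arXiv:2611.14913.

\bibitem{LSS1} J. Leng, A. Sah and M. Sawhney, \textit{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

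\bibitem{LSS2} J. Leng, A. Sah and M. Sawhney, \textit{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.

\bibitem{Pe} S. Peluse, \textit{Bounds for sets with no polynomial progressions}, Forum Math. Pi \textbf{8} (2020), e16.

\bibitem{PP} S. Peluse and S. Prendiville, \textit{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024), 865--903.

\bibitem{Pr} S. Prendiville, \textit{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. 2017, Paper No.~5.

\bibitem{Ra} R. Rado, \textit{Studien zur Kombinatorik}, Math. Z. \textbf{36} (1933), 424--480.

\bibitem{RTTV} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, \textit{Dense subsets of pseudorandom sets}, Proc. 49th IEEE FOCS (2008), 76--85.

\bibitem{Sa} T. Sanders, \textit{Bootstrapping partition regularity of linear systems}, Proc. Edinb. Math. Soc. \textbf{63} (2020), 630--653.

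\bibitem{Sc} W. M. Schmidt, \textit{Small fractional parts of polynomials}, CBMS Regional Conf. Ser. in Math. \textbf{32}, Amer. Math. Soc., 1977.

\bibitem{SW} X. Shao and M. Wang, \textit{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, arXiv:2505.16822.

\bibitem{Sh} S. Shelah, \textit{A partition theorem}, Sci. Math. Jpn. \textbf{56} (2002), 413--438.

\bibitem{TZ} T. Tao and T. Ziegler, \textit{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016, Paper No.~13.

\bibitem{Wa} M. Walters, \textit{Combinatorial proofs of the polynomial van der Waerden theorem and the polynomial Hales--Jewett theorem}, J. London Math. Soc. \textbf{61} (2000), 1--12.

\end{thebibliography}
\end{document}
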